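\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Que}[Thm]{Question}

\def\vep{\varepsilon}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\CC{\mathbb{C}}
\def\id{\operatorname{id}}

\begin{document}

\title[Prescribed entropy for real analytic families]{Prescribed topological entropy for real analytic families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every upper semicontinuous function $H:[0,1]\to[0,+\infty)$ is the topological entropy along a real analytic family of diffeomorphisms of $S^1\times S^2$, and along a real analytic family of maps of the two-torus. This is the converse of the semicontinuity theorem of Yomdin and Newhouse, in the lowest possible dimensions. In particular, analyticity gives no modulus of semicontinuity for the entropy.
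\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a continuous map of a compact metric space $M$. For $n\le\infty$ put
$$B_n(f,x,\vep)=\{y\in M\mid d(f^ix,f^iy)<\vep,\ 0\le i<n\},$$
and let $r_n(f,\Lambda,\vep)$ be the least number of such balls needed to cover $\Lambda\subset M$. The entropy of $\Lambda$ is
$$h(f,\Lambda)=\lim_{\vep\to0}h(f,\Lambda,\vep),\qquad h(f,\Lambda,\vep)=\limsup_{n\to\infty}\frac1n\log r_n(f,\Lambda,\vep).$$
The topological entropy is $h(f)=h(f,M)$, and the $\vep$-tail entropy is
$$h^*(f,\vep)=\sup_{x\in M}h(f,B_\infty(f,x,\vep)).$$
By Bowen \cite{Bow72}, $h(f)-h(f,M,\vep)\le h^*(f,\vep)$.

For $C^\infty$ maps of a compact manifold the tail entropy tends to zero with $\vep$, and $f\mapsto h(f)$ is upper semicontinuous. This is due to Yomdin \cite{Yom87}, Newhouse \cite{New89} and Buzzi \cite{Buz97}. In \cite{Yom91} Yomdin began a quantitative version of the theory for real analytic maps, with the aim of finding a modulus of semicontinuity for the entropy. Its first half concerns the scale $\vep$, and there analyticity does give universal estimates. Yomdin treated surfaces. Liao \cite{Liao} proved in every dimension that $h^*(f,\vep)\le C(f)a(\vep)$, with a function $a(\vep)\to0$ independent of $f$. Binyamini and Novikov \cite{BN}, using work of Burguet, Liao and Yang \cite{BLY}, showed that one can take $a(\vep)=\log|\log\vep|/|\log\vep|$. The modulus of semicontinuity derived from such estimates in \cite{BLY} also involves the speed of convergence in $n$, which they do not control; see also the discussion of the remainder term in \cite{Yom14}.

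Call $(f_t)_{t\in[0,1]}$ a \emph{real analytic family} if $(t,x)\mapsto f_t(x)$ is real analytic on a neighborhood of $[0,1]\times M$. The second half of the problem is the following.

\begin{Que}\label{que}
Is there a function $a$ with $\lim_{t\to0}a(t)=0$ such that every real analytic family on $M$ satisfies $h(f_t)\le h(f_0)+Ca(t)$ for some $C$? More generally, which functions are of the form $t\mapsto h(f_t)$?
\end{Que}

\begin{Rem}\label{low}
The entropy is continuous on the space of $C^\infty$ maps in dimension one \cite{Mis79,ALM} and on the space of $C^\infty$ diffeomorphisms in dimension two \cite{Kat80,New89}. In all higher dimensions it can jump, as Misiurewicz observed \cite{Mis71,Milnor}: consider the product of a horseshoe with a saddle-node bifurcation. In the $C^\infty$ category one can build on this mechanism with bump functions. Lin and Tian \cite{LT} recently did so to prescribe the entropy as a function of the invariant measure, for one diffeomorphism in dimension three. An analytic family admits no local modification.
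\end{Rem}

We show that, as soon as the dimension allows a single jump, upper semicontinuity is the only restriction.

\begin{main}\label{ThmA}
For a function $H:[0,1]\to[0,+\infty)$ the following are equivalent:
\begin{enumerate}
\item $H$ is upper semicontinuous;
\item there is a real analytic family of diffeomorphisms $f_t$ of $S^1\times S^2$ such that $h(f_t)=H(t)$ for every $t\in[0,1]$.
\end{enumerate}
\end{main}

\begin{main}\label{ThmB}
The same equivalence holds for real analytic families of maps of the torus $\mathbb T^2$.
\end{main}

\begin{Rem}
Both dimensions are optimal by Remark \ref{low}. Products with the identity give examples in all higher dimensions. Our families are skew products $f_t(\theta,v)=(g_t(\theta),A_\theta(v))$ in which the maps $A_\theta$ are explicit and only the circle diffeomorphism $g_t$ depends on $t$.
\end{Rem}

\begin{maincor}
Among real analytic families of diffeomorphisms of $S^1\times S^2$, and among those of maps of $\mathbb T^2$, there are:
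\begin{enumerate}
\item for any $a:(0,1]\to(0,+\infty)$ with $\lim_{t\to0}a(t)=0$, a family with $h(f_0)=0$ and $h(f_t)/a(t)\to+\infty$ as $t\to0$;
\item for any closed set $E\subset[0,1]$, a family with $h(f_t)=1$ on $E$ and $h(f_t)=0$ elsewhere;
\item a family whose entropy is discontinuous at Lebesgue almost every parameter.
\end{enumerate}
\end{maincor}

For (1) take $H$ continuous with $H(0)=0$ and $H\ge\sqrt a$ near $0$. For (2) take $H=1_E$. For (3) take $H=\sum_k2^{-k}1_{E_k}$, where the $E_k$ are Cantor sets whose measures tend to $1$.

The proof uses the approximation by conjugation method of Anosov and Katok \cite{AK} on the base circle. At each stage the base is periodic, one fiber has zero entropy and another has positive entropy. A very slow drift between them multiplies the entropy by a prescribed factor $s(t)$. Three points make it possible to repeat this step indefinitely: (i) a time reversal symmetry reproduces both fibers at the next stage; (ii) horseshoes with nearly all the entropy of the second fiber are homoclinically related to a point fixed by every $A_\theta$, so they survive the drift; (iii) sums of Gaussians provide conjugacies which keep a fixed complex domain in $t$. For (ii) we follow the way Obata \cite{Obata} treats the standard map, after Crovisier and Pujals \cite{CP}. The use of entire conjugacies without critical points comes from Ch\'eritat \cite{Che}. Loss of hyperbolicity near critical phases is also the source of the discontinuity of Lyapunov exponents found by Wang and You \cite{WY} for smooth quasi-periodic cocycles.

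We shall use the following known results, in which all maps are $C^\infty$ and all manifolds are compact.
\begin{itemize}
\item[(E1)] If $f_n\to f$ in the $C^\infty$ topology and $f_n$-invariant probabilities $\mu_n$ converge to $\mu$, then $\limsup h_{\mu_n}(f_n)\le h_\mu(f)$. In particular $h$ is upper semicontinuous \cite{New89,Buz97}.
\item[(E2)] The exponential growth rate of the length of the iterates of a smooth compact arc is at most $h(f)$ \cite{Yom87}.
\item[(E3)] A surface diffeomorphism with $h(f)>\chi>0$ has a horseshoe of entropy larger than $\chi$ \cite{Kat80}, \cite[Supplement]{KH}.
\end{itemize}

\section{Proof of Theorem \ref{ThmA}}

By (E1), (2) implies (1). Fix an upper semicontinuous function $H\ge0$; it is bounded. Fix a large constant $K$, depending only on $\max H$, and put $L=2K$.

Let $S^2\subset\RR^3$ be the unit sphere, $O=(0,0,1)$, and $R_\beta$ the rotation by the angle $\beta$ about the $z$-axis. Write $R=R_{\pi/2}$, $Z=R_\pi$, and
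$$X(x,y,z)=(x,\ y\cos Kx+z\sin Kx,\ z\cos Kx-y\sin Kx),$$
$$Y=RX^{-1}R^{-1},\qquad J=XRX^{-1},\qquad A_\theta=JR_{\pi\theta}.$$
These maps preserve area, fix $O$ and commute with $Z$. Moreover $J^2=R^2=Z$. We write $F\equiv F'$ if $F'\in\{F,ZF\}$. In that case $F^2=F'^2$, so $h(F)=h(F')$.

For a diffeomorphism $g$ of $\RR$ with $g(\theta+1)=g(\theta)+1$, define
$$f_g(\theta,v)=(g(\theta),A_\theta(v)),\qquad(\theta,v)\in\RR/2\ZZ\times S^2.$$
We shall obtain $f_t=f_{g_t}$ as a limit of families with periodic base.

\subsection*{The base maps}
Let $\Delta=\{t\in\CC\mid|t|\le2\}$. Let $\mathcal B$ be the space of continuous functions $g_t(\theta)$ on $\Delta\times\{|\operatorname{Im}\theta|\le1\}$ which are holomorphic in the interior, real at real points, and satisfy $g_t(\theta+1)=g_t(\theta)+1$. It is complete for the uniform distance. Let $\mathcal G$ be the set of functions $G_t(\theta)$, holomorphic near $\Delta\times\CC$ and real at real points, such that
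$$G_t(\theta+1)=G_t(\theta)+1,\qquad G_t(-\theta)=-G_t(\theta),\qquad G_t'(\theta)\neq0\quad\text{on }\Delta\times\CC.$$
This set is closed under composition in $\theta$. For real $t$, the map $G_t$ is a diffeomorphism of $\RR$ fixing $0$ and $1/2$.

A \emph{stage} is a pair $(G,p/q)$, with $G\in\mathcal G$, $q$ odd and $p$ prime to $q$, such that
$$g_t(\theta)=G_t^{-1}\big(G_t(\theta)+p/q\big)$$
extends to an element of $\mathcal B$. For such $p/q$ there are arbitrarily large odd $\tilde q$, and integers $\tilde p$, with $\tilde pq-p\tilde q=1$.

\begin{Lem}\label{close}
Let $(G,p/q)$ be a stage and let $P\in\mathcal G$ commute with the translation by $1/q$. For large $\tilde q$ as above, $(P\circ G,\tilde p/\tilde q)$ is a stage, and its base map $\tilde g$ tends to $g$ in $\mathcal B$ as $\tilde q\to\infty$.
\end{Lem}

\begin{proof}
The map $\tilde g_t$ is $g_t$ followed by the flow of the vector field $1/(P_t\circ G_t)'$ for the time $1/(q\tilde q)$. This vector field is periodic and holomorphic near all of $\Delta\times\CC$. Hence its flow is defined on any given strip for small times, and tends uniformly to the identity there.
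\end{proof}

\begin{Lem}\label{gauss}
Let $\xi_1,\dots,\xi_l\in[0,\frac1{2q}]$ be distinct, and let $s_1,\dots,s_l:[0,1]\to[0,1]$ be continuous with sum $1$. For every small $\vep>0$ there is $P\in\mathcal G$, commuting with the translation by $1/q$, with the following property. For all $t\in[0,1]$, the probability $2qP_t'(\xi)\,d\xi$ on $[0,\frac1{2q}]$ gives the $\vep$-neighborhood of $\xi_i$ a mass within $\vep$ of $s_i(t)$, and has density less than $\vep$ outside these neighborhoods.
\end{Lem}

\begin{proof}
Choose real polynomials $a_i$ with sum $1$, positive on $[-5,5]$ and close to $s_i$ on $[0,1]$. Uniformly for $t\in\Delta$,
$$\sqrt{\kappa/\pi}\int_{-5}^5a_i(\tau)e^{-\kappa(t-\tau)^2}d\tau\longrightarrow a_i(t)\qquad(\kappa\to\infty).$$
Indeed, integration over $\RR$ gives $\sum_ka_i^{(2k)}(t)/(k!(4\kappa)^k)$, and $\operatorname{Re}(t-\tau)^2\ge(|\tau|-2)^2-4\ge5$ for $|\tau|\ge5$. Taking Riemann sums, we approximate $a_i$ uniformly on $\Delta$ by a finite sum $\sum_je^{u_{ij}(t)}$, with real quadratic polynomials $u_{ij}$.

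Choose disjoint closed intervals $I_{ij}\subset(0,\frac1{2q})$ of equal length $\ell$, with $I_{ij}$ in the $\vep/2$-neighborhood of $\xi_i$. Put $u(t,\xi)=u_{ij}(t)-\log\ell$ on $I_{ij}$, and let $u$ be a very negative constant on the rest of $[0,\frac1{2q}]$. Make $u$ continuous by linear interpolation on very short intervals. Then replace its three coefficients, as a polynomial in $t$, by uniformly close real even trigonometric polynomials of period $1/q$. If all these approximations are fine enough, $c(t)=\int_0^{1/2q}e^{u(t,\xi)}d\xi$ is close to $1$ on $\Delta$. In particular it does not vanish there, and
$$P_t(\xi)=\frac1{2q\,c(t)}\int_0^\xi e^{u(t,\xi')}d\xi'$$
has the required properties.
\end{proof}

Given a stage, put $\theta_j=g_t^j(\theta)$ and consider the return map
$$F_{t,\theta}=A_{\theta_{q-1}}\cdots A_{\theta_1}A_{\theta_0}.$$
By Remark \ref{low}, $h(F_{t,\theta})$ is continuous in $(t,\theta)$. It has period $1/q$ in the coordinate $\xi=G_t(\theta)$. We write $F_t=F_{t,1/2}$.

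\begin{Lem}\label{sym}
Let $\theta\in\{0,1/2\}$ and $U=A_{\theta_{(q-1)/2}}\cdots A_{\theta_0}$. Then
$$F_{t,\theta}\equiv R_{\pi\theta}\,U^{-1}JU.$$
Consequently $F_{t,0}^4=\id$ and $RF_t^{-1}R^{-1}\equiv F_t$. For $\theta=1/2$, the spectral radius of $d_OF_t$ is $\|d_O(X^{-1}U)\|^2$.
\end{Lem}

\begin{proof}
Write $q=2k+1$ and $r_j=R_{\pi\theta_j}$. As $G_t$ is odd, $\theta_{q-j}+\theta_j=p+2\theta$ is an integer, so $r_{q-j}\equiv r_j^{-1}$. Put $W=(r_kJ)\cdots(r_1J)$. Then $U=JWr_0$, and the last $k$ factors of $F_{t,\theta}$ give $(Jr_1^{-1})\cdots(Jr_k^{-1})\equiv W^{-1}$. Since $W^{-1}=r_0U^{-1}J$, the formula follows. The next two assertions come from $J^2=R^2=Z$. Finally, $u=d_O(X^{-1}U)$ has determinant $1$, so $d_OR\,u^{-1}(d_OR)^{-1}=u^T$. Hence $d_OF_t=\pm u^Tu$.
\end{proof}

\subsection*{Admissible maps}
A \emph{block} is an area preserving $C^\infty$ diffeomorphism $B$ of $S^2$, fixing $O$, such that
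$$\|dB^{\pm1}\|<L,\qquad\|\nabla dB^{\pm1}\|<L^2,$$
where $\nabla$ is the covariant derivative. The maps $R_\beta$ and $R_\beta X^{\pm1}R_{\beta'}$ are blocks, so $A_\theta$ is a product of two blocks. We say that $B$ is \emph{near} $X$ if the $C^1$ distance from $B^{\pm1}$ to $X^{\pm1}$ is less than $1/K$, and similarly for $Y$.

In a product of blocks $B_m\cdots B_1$, with indices taken modulo $m$, call $j$ \emph{regular} if $B_j,B_{j+1},B_{j+2},B_{j+3}$ are near $X,Y,X,Y$ respectively. Let $\lambda(F)$ be the logarithm of the spectral radius of $d_OF$, and let $\eta=10^{-4}$. We call $F$ \emph{admissible} if $F\equiv B_m\cdots B_1$ for some blocks with more than $m/3$ regular indices, and
\begin{equation}\label{adm}
\min\{h(F),\lambda(F)\}>(1-\eta)\,m\log L.
\end{equation}

Let $\varrho=\sqrt{1-x^2}$. An \emph{$x$-arc} is a smooth arc in $\{\varrho\ge K^{-0.1}\}$ which is parametrized by $x$, over an interval of length $K^{-0.6}$, with speed at most $K^{0.1}$. It is \emph{central} if it lies in $\{|x|\le1/5\}$. An \emph{$x$-crossing} is an arc in $\{z>0,\ |y|<1/4\}$ which is parametrized by $x\in[-1/4,1/4]$ with $|dy/dx|<1$. Exchanging $x$ and $y$, we define $y$-arcs and $y$-crossings. Every $x$-crossing meets every $y$-crossing transversally.

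\begin{Lem}\label{twist}
Let $B$ be near $X$. Under $B$ and under $B^{-1}$, the image of an $x$-arc contains a central $y$-arc, and the image of a central $x$-arc contains a $y$-crossing. The same holds near $Y$ with $x$ and $y$ exchanged. Moreover, $XY$ is admissible and $h(XY)>\max H$.
\end{Lem}

\begin{proof}
On an $x$-arc write $(y,z)=\varrho(\sin\phi,\cos\phi)$. Then $|d\phi/dx|\le K^{0.2}$ and $|d\varrho/dx|\le K^{0.1}$. The map $X^{\pm1}$ replaces $\phi$ by $\psi=\phi\pm Kx$, which varies by about $K^{0.4}$. Consider a subarc on which $\psi$ runs through $[-1,1]$ modulo $2\pi$. Its image satisfies $z\ge\varrho/2$ and $|dy/dx|\ge K\varrho/2$, has speed at most $1.1K\varrho$, and its $y$ coordinate covers $[-0.8\min\varrho,\,0.8\min\varrho]$. As a curve parametrized by $y$ it therefore has speed less than $3$. Replacing $X^{\pm1}$ by $B^{\pm1}$ changes positions by at most $K^{-1}$ and $x$-derivatives by at most $K^{-0.9}$. Both assertions follow, since $\varrho>0.97$ on a central arc. Conjugation by $R$ gives the statement for $Y$.

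The same computation applies to an arc parametrized by $x\in[-1/5,1/5]$ with speed at most $3$. Its image under $X$ contains at least $K/20$ disjoint arcs parametrized by $y\in[-1/5,1/5]$ with speed at most $3$, and symmetrically for $Y$. By (E2), $h(XY)\ge2\log(K/20)$. Now $XY\equiv JR$ is the map $F_t$ of the stage $(\id,0/1)$, so $\lambda(XY)\ge2\log K$ by Lemma \ref{sym}. One of the two indices of the product $XY$ is regular, and (\ref{adm}) holds with $m=2$ for large $K$.
\end{proof}

\begin{Prop}\label{related}
Let $F=B_m\cdots B_1$ be admissible and $\chi<h(F)$. Then $O$ is a saddle homoclinically related to a horseshoe of entropy larger than $\chi$.
\end{Prop}

\begin{proof}
Call a periodic saddle \emph{strong} if its positive Lyapunov exponent exceeds $(1-\eta)m\log L$. By (\ref{adm}), $O$ is strong, and we may assume $\chi>(1-\eta)m\log L$. The horseshoe given by (E3) then contains a strong saddle, by Ruelle's inequality and the density of periodic measures. So it suffices to show that, for any strong saddles $w$ and $w'$, the unstable manifold of the orbit of $w$ meets the stable manifold of the orbit of $w'$ transversally.

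Apply the periodic sequence of blocks to $w$ and to an unstable vector at $w$. This gives points $w_j=B_j(w_{j-1})$ and vectors $u_j=dB_j(u_{j-1})$, $j\in\ZZ$. The periodic sequence $1-\log_L(|u_j|/|u_{j-1}|)$ is nonnegative and has mean less than $\eta$. By the maximal ergodic inequality, the indices $j$ such that
\begin{equation}\label{pliss}
|u_{j-n}|\le L^{-0.99n}|u_j|\qquad\text{for all }n\ge1
\end{equation}
have density at least $0.99$.

We claim that if (\ref{pliss}) holds and $B_j$ is near $X$, then the unstable manifold of $w_{j-1}$ contains an $x$-arc. Take $j=0$ and $|u_0|=1$, so that $L^{-n}\le|u_{-n}|\le L^{-0.99n}$. Let $\gamma_i:\RR\to S^2$ be the linearizing parametrizations of the unstable manifolds, with $\gamma_i=B_i\circ\gamma_{i-1}$ and $\gamma_i'(0)=u_i$. Up to linear changes of parameter there are finitely many of these curves. Hence, on any bounded interval,
\begin{equation}\label{far}
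|\gamma'_{-n}|/|u_{-n}|\to1,\qquad|\nabla\gamma'_{-n}|=O(|u_{-n}|^2)\qquad(n\to\infty).
\end{equation}
Let $r\le L^{1/2}$ be maximal such that $|\gamma'_{-n}|\le2|u_{-n}|$ on $[-r,r]$ for all $n\ge1$. We iterate the inequality $|\nabla\gamma_i'|\le L|\nabla\gamma'_{i-1}|+L^2|\gamma'_{i-1}|^2$. By (\ref{far}) the remainder tends to zero, and on $[-r,r]$ we get
$$|\nabla\gamma'_{-n}|\le\sum_{k>n}L^{k-n+1}\cdot4L^{-1.98k}\le5L^{0.02-1.98n}.$$
The acceleration in $\RR^3$ exceeds this by at most $|\gamma'_{-n}|^2$. Therefore
$$|\gamma'_{-n}-u_{-n}|\le9L^{0.52-1.98n}\le9L^{-0.46}|u_{-n}|\qquad\text{on }[-r,r],\quad n\ge1.$$
Together with (\ref{far}), this forces $r=L^{1/2}$. Next, since $B_0$ is near $X$,
$$L^{0.99}|u_{-1}|\le|u_0|\le2|u_{-1}|+K\varrho(w_{-1})\,|dx(u_{-1})|.$$
Thus $\varrho(w_{-1})\ge K^{-0.01}$ and $|dx(u_{-1})|\ge K^{-0.01}|u_{-1}|$. So $\gamma_{-1}([-r,r])$ is parametrized by $x$ with speed at most $2K^{0.01}$, over an interval of length at least $L^{-1/2}K^{-0.01}$. Its own length is at most $4L^{-0.49}$, so it stays in $\{\varrho\ge K^{-0.1}\}$. The claim follows.

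As area is preserved, $w'$ is strong for $F^{-1}$, and the same argument applies to its stable manifold and the inverse blocks. The regular indices have density more than $1/3$, and the two exceptional sets have density at most $0.01$ each. Hence there is a regular $j$ such that the unstable manifold of $w_{j-1}$ contains an $x$-arc and the stable manifold of $w'_{j+3}$ contains a $y$-arc. By Lemma \ref{twist}, the image of the first arc under $B_{j+1}B_j$ contains an $x$-crossing, and the image of the second under $B_{j+2}^{-1}B_{j+3}^{-1}$ contains a $y$-crossing. These meet transversally.
\end{proof}

The next lemma says that such a horseshoe survives large but rare interruptions, provided that they have the form produced by Lemma \ref{sym}. All maps in it are area preserving $C^\infty$ diffeomorphisms of $S^2$ fixing $O$.

\begin{Lem}\label{junction}
Suppose that $O$ is a saddle of $F$, homoclinically related to a horseshoe of entropy larger than $\chi>0$. There are a $C^2$ neighborhood $\mathcal U$ of $F$ and a constant $C$ with the following property. If $E=E_N\cdots E_1$ with $E_i\in\mathcal U$, and if $D_1,D_2$ satisfy $(d_OD_i)^2=-\id$ and $\|D_i\|_{C^2}\le Q$, where $Q\ge2$, then
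$$h(D_2E^{-1}D_1E)\ge2N\chi-C\log Q.$$
\end{Lem}

\begin{proof}
The constants $C_0,C_1,\dots$ below depend only on $F$ and $\chi$. Take a chart centered at $O$ in which the area form $\omega$ is standard and $d_OF$ is diagonal and expands the first axis. We use the maximum norm. Call a vector \emph{horizontal} if its slope is at most $1/2$ in absolute value. A \emph{$u$-curve} is a smooth graph over $[-r,r]$, contained in $[-r,r]^2$, with horizontal tangents. Define vertical vectors and $s$-curves symmetrically.

For small $r$ and $\mathcal U$ there is $\mu>1$ such that, on $[-2r,2r]^2$, the maps of $\mathcal U$ send horizontal vectors to horizontal vectors and expand them by $\mu$. They also preserve the cone of slopes at most $1/4$, and act on $u$-curves by graph transforms contracting the uniform distance by $1/\mu$. We record three facts, which hold as well for the inverse maps and $s$-curves.

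(a) The image of a $u$-curve under $j$ maps of $\mathcal U$ contains a $u$-curve passing within $2r\mu^{-j}$ of $O$. To see this, compare it with the image of the first axis.

(b) Let an arc with horizontal tangents extend by $\rho$ on both sides of a point at distance $\tau$ from $O$. Its image under $j=\lceil\log_\mu(2r/\rho)\rceil$ maps of $\mathcal U$ contains a $u$-curve, provided that $C_0^j\tau\le r/10$. Here $C_0$ is a common Lipschitz constant.

(c) There is $k$ such that, after shrinking $\mathcal U$, the image of any $u$-curve under $k$ maps of $\mathcal U$ contains at least $e^{k\chi}$ disjoint $u$-curves. For $F$ this is the usual consequence of the homoclinic relation: go from $O$ to a small Markov rectangle of the horseshoe, follow any long itinerary returning to that rectangle, and come back to $O$. For fixed $k$ the property persists under $C^1$ small perturbations.

We now carry a $u$-curve through $D_1$. Let $B=E_N\cdots E_{N-j+1}$ and $T=B^{-1}D_1B$. Denote by $b,d,\ell$ the derivatives of $B,D_1,T$ at $O$. As $d^2=-\id$, the quadratic form $v\mapsto\omega(v,dv)$ is definite with determinant $1$. Hence $|\omega(v,dv)|\ge|v|^2/(C_1Q)$. Let $v$ be a horizontal unit vector, so that $|bv|\ge\mu^j$. Let $e$ be a unit vector with $be$ on the second axis. Then $|be|\le\mu^{-j}$, and $e$ has inverse slope at most $1/4$. Since $b$ preserves $\omega$,
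$$|\omega(v,\ell v)|=|\omega(bv,dbv)|\ge\frac{|bv|^2}{C_1Q},\qquad|\omega(e,\ell v)|=|\omega(be,dbv)|\le C_1Q\,|be|\,|bv|.$$
It follows that $|\ell v|\ge|bv|^2/(2C_1Q)$, and that the angle between the lines of $e$ and $\ell v$ is $O(Q^2\mu^{-2j})$. Take $j=\lceil C_2\log Q\rceil$ with $C_2$ large. Then $|\ell v|\ge2$, and $\ell v$ has inverse slope at most $1/3$.

We have $\|T\|_{C^2}\le Q^{C_3}$. So, within distance $Q^{-C_4}$ of $O$, the derivative of $T$ sends horizontal vectors to vertical vectors without contracting them. If a $u$-curve passes within $Q^{-C_5}$ of $O$, with $C_5$ large, then its image under $T$ contains an arc to which (b) applies, for the inverse maps and $\rho=Q^{-C_4}/2$. Combining this with (a), we find $k_0\le C_6\log Q$ such that
$$(E_N\cdots E_{N-k_0+1})^{-1}D_1(E_N\cdots E_{N-k_0+1})$$
sends every $u$-curve over an $s$-curve. In the same way $(E_{k_0}\cdots E_1)D_2(E_{k_0}\cdots E_1)^{-1}$ sends every $s$-curve over a $u$-curve. We may assume $N\ge2k_0$, since otherwise the lemma is trivial for large $C$.

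Between these two passages there are $N-2k_0$ factors of $E$ or of $E^{-1}$, to which we apply (c). Thus a cyclic conjugate of $D_2E^{-1}D_1E$ sends every $u$-curve over at least $e^{2(N-2k_0-k)\chi}$ disjoint $u$-curves. We conclude by (E2).
\end{proof}

\subsection*{The induction}
Call a stage \emph{good} if, for every $t\in[0,1]$, the map $F_t$ is admissible and $h(F_t)>qH(t)$. By Lemma \ref{twist}, the stage $(\id,0/1)$ is good.

\begin{Prop}\label{step}
Let $(G,p/q)$ be a good stage with base map $g$, and let $H^+>H$ be continuous. Then there are good stages whose base maps $\tilde g$ are arbitrarily close to $g$ in $\mathcal B$ and satisfy $h(f_{\tilde g_t})<H^+(t)$ for all $t\in[0,1]$.
\end{Prop}

\begin{proof}
The continuous function $\min\{H^+(t),h(F_t)/q\}$ exceeds $H$ by at least a positive constant. Subtracting a smaller constant, we get a continuous $\overline H$ with
$$H(t)<\overline H(t)<\min\{H^+(t),h(F_t)/q\}.$$
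Put $s(t)=q\overline H(t)/h(F_t)\in(0,1)$. For large $n$, let $P_n$ be given by Lemma \ref{gauss} for the points $0,\frac1{2q}$, the weights $1-s,s$, and $\vep=1/n$. Since $q$ is odd, $\frac12\in\frac1{2q}+\frac1q\ZZ$. Since $h(F_{t,0})=0$ by Lemma \ref{sym}, we have
\begin{equation}\label{mean}
\frac1q\int_0^1h\big(F_{t,G_t^{-1}(\xi)}\big)\,P_{n,t}'(\xi)\,d\xi\longrightarrow\overline H(t)\qquad\text{uniformly in }t.
\end{equation}

By Lemma \ref{close}, choose a stage $(P_n\circ G,p_n/q_n)$, with $p_nq-pq_n=1$ and $q_n\ge n$, whose base map $g_n$ is within $1/n$ of $g$. In the coordinate $P_{n,t}(\xi)$, a $g_{n,t}$-invariant probability on $\RR/\ZZ$ is invariant under the translation by $1/q_n$. Taking $q_n$ large, we may therefore assume that all such probabilities are within $1/n$ of $P'_{n,t}(\xi)\,d\xi$, in a fixed metric for weak convergence.

Let $t_n\to t$, possibly along a subsequence of the integers. Write $\tilde f_n=f_{g_{n,t_n}}$, and let $\tilde F_n$ be the return map of the $n$-th new stage at $(t_n,1/2)$. We shall prove that
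\begin{equation}\label{goal}
\limsup_n h(\tilde f_n)\le\overline H(t)\le\liminf_n\frac{h(\tilde F_n)}{q_n},\qquad\tilde F_n\text{ is admissible for large }n.
\end{equation}
This suffices. Indeed, if the $n$-th stage failed at a parameter $t_n$ for infinitely many $n$, a convergent subsequence would contradict (\ref{goal}), because $H$ is upper semicontinuous and $H^+$ is continuous.

\smallskip
\noindent\emph{The upper bound.}
Choose $\tilde f_n$-invariant probabilities with entropy at least $h(\tilde f_n)-1/n$, and let $\mu$ be any limit point. It is $f_{g_t}$-invariant. The map $f_{g_t}^{2q}$ preserves each fiber and acts on it by $F_{t,\theta}^2$, up to $Z$. By the ergodic decomposition and (\ref{mean}),
$$h_\mu(f_{g_t})\le\frac1q\int h(F_{t,\theta})\,d\mu(\theta,v)=\overline H(t).$$
The first inequality of (\ref{goal}) follows from (E1).

\smallskip
\noindent\emph{The lower bound.}
Let $\theta_j=g_{n,t_n}^j(1/2)$. Then $P_{n,t_n}(G_{t_n}(\theta_{iq}))=\frac12+\frac i{q_n}$ modulo $1$. Put
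$$N=\Big\lfloor\Big(s(t_n)-\frac1n\Big)\frac{q_n}{2q}\Big\rfloor,\qquad N'=\Big\lceil\Big(s(t_n)+\frac1n\Big)\frac{q_n}{2q}\Big\rceil.$$
By the choice of $P_n$, the point $G_{t_n}(\theta_{iq})$ is, modulo $1$, within $1/n$ of $\frac12$ for $0\le i\le N$. It is within $1/n$ of $\frac12+\frac1{2q}\in\frac1q\ZZ$ for $N'\le i\le q_n/2q$.

Let $F=B_m\cdots B_1\equiv F_t$ be as in the definition of admissibility. Write the map $U$ of Lemma \ref{sym}, for the new stage, as
$$U\equiv VE,\qquad E=E_N\cdots E_1,\qquad E_i\equiv A_{\theta_{iq-1}}\cdots A_{\theta_{(i-1)q}}.$$
With a suitable choice of the factors $Z$, the maps $E_1,\dots,E_N$ tend to $F$ in the $C^\infty$ topology as $n\to\infty$, uniformly in $i$. For $N'<i\le q_n/2q$, the maps $E_i$ tend in the same way to a fixed conjugate of $F_{t,0}$, whose fourth power is the identity. So, for any fixed $l$ and large $n$, the product of $4l$ consecutive maps $E_i$ in this range is a single block. Since $l$ is arbitrary and $N'-N=o(q_n)$, the map $V$ is a product of $o(q_n)$ blocks. The same is then true of $D=V^{-1}JV$. In particular the $C^2$ norms of $V^{\pm1}$ and $D$ are at most $e^{o(q_n)}$.

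By Lemma \ref{sym},
$$\tilde F_n\equiv RE^{-1}DE,\qquad(d_OR)^2=(d_OD)^2=-\id.$$
Proposition \ref{related} and Lemma \ref{junction} apply for every positive $\chi<h(F)$, and give
\begin{equation}\label{hlow}
h(\tilde F_n)\ge2Nh(F)-o(q_n).
\end{equation}
As $2N/q_n\to s(t)/q$, this is the second inequality of (\ref{goal}).

\smallskip
\noindent\emph{Admissibility.}
For large $n$ the maps $d_OE_1,\dots,d_OE_N$ preserve any given thin cone around the unstable direction of $d_OF$. Hence $\log\|d_OE\|\ge N\lambda(F)-o(N)$, and Lemma \ref{sym} gives
\begin{equation}\label{llow}
\lambda(\tilde F_n)\ge2N\lambda(F)-o(q_n).
\end{equation}
Now write $\tilde F_n\equiv(RE^{-1}R^{-1})(RD)E$. By Lemma \ref{sym}, the maps $RE_i^{-1}R^{-1}$, $i\le N$, also tend to $F$, up to $Z$. A map $F'$ close to $F$ is the product $(F'F^{-1}B_m)B_{m-1}\cdots B_1$, and the conditions defining blocks and nearness are open. Thus $\tilde F_n$ is, up to $Z$, a product of $2Nm+o(q_n)$ blocks, in which the proportion of regular indices is at least that of $F$, minus $o(1)$. Since $s(t)>0$, we have $o(q_n)=o(N)$. The strict inequalities in the definition of admissibility therefore pass from $F$ to $\tilde F_n$, by (\ref{hlow}) and (\ref{llow}).
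\end{proof}

We can now finish the proof of Theorem \ref{ThmA}. Choose continuous functions $H_k>H$ decreasing pointwise to $H$. Let $\mathcal O_k\subset\mathcal B$ be the set of $g$ such that, for all $t\in[0,1]$, we have $g_t'>0$ on $\RR$ and $h(f_{g_t})<H_k(t)$. By Cauchy's estimates, (E1) and the compactness of $[0,1]$, this set is open. Proposition \ref{step} gives inductively good stages, with base maps $g^{(k)}$, and nested closed balls $\mathcal V_k\subset\mathcal O_k$ centered at $g^{(k)}$, with positive radii tending to $0$. Let $g$ be their common point. Then $f_t=f_{g_t}$ is a real analytic family of diffeomorphisms, and $h(f_t)\le\inf_kH_k(t)=H(t)$.

On the other hand, every good stage has entropy at least $h(F_t)/q>H(t)$. By (E1) once more,
$$h(f_t)\ge\limsup_{k\to\infty}h\big(f_{g^{(k)}_t}\big)\ge H(t).$$
This proves Theorem \ref{ThmA}. \hfill$\Box$

\section{Proof of Theorem \ref{ThmB}}

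We keep the base maps and change the fiber. On $\RR/\ZZ\times\RR/2\pi\ZZ$ let
$$f_g(\theta,y)=(g(\theta),A_\theta(y)),\qquad A_\theta(y)=\sin^2(\pi\theta)\,S(y),\qquad S(y)=K\arctan(K\sin y).$$
Stages and return maps are defined as before. Again $h(F_{t,\theta})$ is continuous, and has period $1/q$ in $\xi=G_t(\theta)$.

The odd maps $A_\theta$ also act on $[-K\pi/2,K\pi/2]$. The projection of this interval to the circle and the map $y\mapsto|y|$ have finite fibers, so they preserve entropy. In computing entropies of return maps we may thus replace $A_\theta$ by $|A_\theta|$, acting on $[0,K\pi/2]$, and we do so without changing notation. Note that
\begin{equation}\label{major}
A_\theta(y)\le A_\theta'(0)\min\Big\{y,\frac{\pi}{2K}\Big\},\qquad A'_\theta(0)=K^2\sin^2(\pi\theta).
\end{equation}
Put $\lambda(F)=\log F'(0)\in[-\infty,+\infty)$. If $\lambda(F)\le0$, then $F(y)\le y$ for all $y$, so $h(F)=0$. We now call $F$ \emph{admissible} if
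\begin{equation}\label{adm1}
h(F)\log K>\lambda(F)\log2>0.
\end{equation}
The interval $[-K\pi/4,K\pi/4]$ contains at least $K/2-2$ laps of $S$, each mapped over the whole interval. So $h(S)\ge\log(K/2-2)$, while $\lambda(S)=2\log K$. Hence the stage $(\id,0/1)$ is good for large $K$. It remains to prove Proposition \ref{step} in this setting, since the passage to the limit is unchanged. The following lemma replaces Proposition \ref{related} and Lemma \ref{junction}.

\begin{Lem}\label{cover}
Let $F=A_{\theta_{q-1}}\cdots A_{\theta_0}$ be admissible, extend $(\theta_j)$ periodically, and let $0<\chi<h(F)$. There are $r,\delta,C>0$ with the following property. Let $Q\ge2$, $N\ge C\log Q$ and $E=A_{\theta'_{Nq-1}}\cdots A_{\theta'_0}$, where $\theta_j'$ is within $\delta$ of $\theta_j$ modulo $1$. Then $[0,1/Q]$ contains at least $e^{N\chi-C\log Q}$ disjoint closed intervals whose images under $E$ contain $[0,r]$.
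\end{Lem}

\begin{proof}
Write $\lambda=\lambda(F)$. We may assume $\chi\log K>\lambda\log2$. By Misiurewicz's theorem \cite{Mis79,ALM}, there are $k$ and a closed interval $I$ containing at least $e^{k\chi}$ disjoint closed intervals, each mapped by $F^k$ over a neighborhood of $I$.

Let $I_0=I$, $I_{j+1}=A_{\theta_j}(I_j)$ and $b_j=\max I_j$. By (\ref{major}), $b_{j+1}\le A'_{\theta_j}(0)b_j$, and this improves by a factor $K$ whenever $b_j\ge\pi/2$. As $b_{kq}\ge b_0$, the latter happens at most $k\lambda/\log K$ times for $j<kq$. Suppose that no $I_j$ has a multiple of $\pi$ in its interior. Then each $I_j$ has at most one interior turning point, and none if $b_j<\pi/2$. So $F^k|_I$ has at most $2^{k\lambda/\log K}<e^{k\chi}$ laps, which is impossible. Hence some $I_j$ has a multiple of $\pi$ in its interior. This persists when the phases $\theta_i$ are slightly changed, and the next image then contains a fixed interval $[0,r']$.

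Next, $F([0,\beta])=[0,\Psi(\beta)]$, where $\Psi$ is the composition of the maps $\beta\mapsto\sin^2(\pi\theta_j)S(\min\{\beta,\pi/2\})$. The function $\Psi$ is concave, nondecreasing and bounded, and $\Psi'(0)>1$. It therefore has a unique positive fixed point, which attracts every $\beta>0$. This point is larger than $b_0$, because $\Psi^k(b_0)>b_0$.

Call $q$ consecutive factors of $E$, starting at a multiple of $q$, a return. For small $r$ and $\delta$ and some $\mu>1$, we have obtained the following. One return maps $[0,\beta]$ over $[0,\mu\beta]$ for all $\beta\le r$. A fixed number of returns maps $[0,r]$ over $I$. Any $k$ consecutive returns map at least $e^{k\chi}$ disjoint subintervals of $I$ over $I$. A fixed number of returns maps $I$ over $[0,r]$. The lemma follows by using these four facts in turn.
\end{proof}

Take a good stage and define $\overline H$ and $s$ as before. The function $\lambda_t(\xi)=\lambda(F_{t,G_t^{-1}(\xi)})$ is even and has period $1/q$. It differs from $\log\sin^2(\pi q\xi)$ by a continuous function of $(t,\xi)$, and it is positive at $\frac1{2q}$. So, for each $n$, the open sets
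$$\{t\mid-1/n<\lambda_t(\xi)<0\},\qquad0<\xi<\tfrac1{2q},$$
cover $[0,1]$. Take a finite subcover, given by points $\xi_i$, and a partition of unity subordinate to it. Multiply the partition by $1-s$ to get weights at the $\xi_i$, and give the weight $s$ to the point $\frac1{2q}$. Let $P_n$ be given by Lemma \ref{gauss} with a small $\vep\le1/n$. The return maps at $\pm\xi_i$ have zero entropy whenever the weight of $\xi_i$ is positive. Hence, if $\vep$ is small enough, (\ref{mean}) holds, and also
\begin{equation}\label{neutral}
\int_0^{1/2q-\vep}|\lambda_t(\xi)|\,P'_{n,t}(\xi)\,d\xi<\frac1n\qquad\text{for all }t\in[0,1].
\end{equation}
Choose $p_n/q_n$ as before. The upper bound in (\ref{goal}) follows in the same way.

For the lower bound keep the previous $\theta_j$ and $N$. A cyclic permutation of the factors of $\tilde F_n$ changes neither $h$ nor $\lambda$, so we replace $\tilde F_n$ by $DE$, where
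$$E=A_{\theta_{Nq-1}}\cdots A_{\theta_{-Nq}},\qquad D=A_{\theta_{q_n-Nq-1}}\cdots A_{\theta_{Nq}}.$$
The phases of the $2N$ returns in $E$ tend uniformly to those of $F_t$.

Cut $D$ into returns and a remainder of fewer than $q$ factors. Let $\Sigma$ be the sum of $|\lambda|$ over these pieces. We claim that $\Sigma=o(q_n)$ if the $q_n$ are chosen large enough. Fix $n$. In the coordinate $\zeta=P_{n,t}(G_t(\theta))$, the function $\log A'_\theta(0)$ differs from $\log\sin^2(\pi\zeta)$ by a continuous function of $(t,\zeta)$. The orbit of $1/2$ consists of the midpoints $(2i+1)/2q_n$. So the points of the orbit within $\tau$ of $\ZZ$ contribute $O(q_n\tau|\log\tau|)$ to $\Sigma$, while the others give Riemann sums. Thus, as $q_n\to\infty$ and uniformly in the parameter $t$, the ratio $\Sigma/q_n$ tends to
$$\int_{|\zeta|\le(1-s(t)+1/n)/2q}\big|\lambda_t(P_{n,t}^{-1}(\zeta))\big|\,d\zeta.$$
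This integral is $O(1/n)$ by (\ref{neutral}) and the choice of $P_n$, which proves the claim.

Put $Q_0=K^{2q}e^\Sigma$. Every initial part of the product $D$ has derivative at most $Q_0$ at $0$, and $D'(0)\ge1/Q_0$. There is $c>0$ such that $|S(y)|\ge K^2y(1-cy)$ for $y\ge0$. By (\ref{major}), the orbit of $y_0=1/(2cq_nQ_0)$ under the factors of $D$ stays below $1/(2cq_n)$. Therefore
$$D(y_0)\ge\frac{y_0}{Q_0}\Big(1-\frac1{2q_n}\Big)^{q_n}\ge\frac{y_0}{2Q_0}=:\frac1Q,\qquad\log Q=o(q_n).$$
So $D([0,r])\supset[0,1/Q]$ for any fixed $r$ and large $n$. By Lemma \ref{cover}, for every positive $\chi<h(F_t)$ the map $DE$ has a horseshoe on $[0,1/Q]$ with at least $e^{2N\chi-C\log Q}$ branches. We obtain
$$h(\tilde F_n)\ge2Nh(F_t)-o(q_n),\qquad\lambda(\tilde F_n)=2N\lambda(F_t)+o(q_n).$$
These estimates give the second inequality of (\ref{goal}), and they show that (\ref{adm1}) passes from $F_t$ to $\tilde F_n$. Proposition \ref{step} follows, and with it Theorem \ref{ThmB}. \hfill$\Box$

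\begin{thebibliography}{99}
\bibitem{Milnor} J. Milnor, Is entropy effectively computable?, note in the Stony Brook list of open problems in dynamical systems.
\end{thebibliography}

\end{document}
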